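\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\mindeg}{mindeg}

\begin{document}

\title[Crossing Number of Knots]
{On the Tail of the Jones Polynomial and the Complexity of the Crossing Number of Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The crossing number of a knot is the least number of crossings in any of its diagrams.
We will show that computing it is NP-hard. This was known for links with an unbounded number of components.
We fuse such a link into a knot by bands that carry long twists. The tail of the Jones polynomial forces every
minimal diagram of the knot to consist of few twist regions, and this allows us to cut the diagram back into components.
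\end{abstract}

\maketitle

\section{Introduction}

The crossing number $c(K)$ is the invariant by which knots have been tabulated since Tait, but little is known about the
cost of computing it. For graphs the corresponding problem is NP-complete, by Garey and Johnson \cite{GJ}.
De Mesmay, Schaefer and Sedgwick \cite{dMSS} proved that the crossing number of a \emph{link} is NP-hard.
Their lower bound comes from the linking numbers between a large number of components. The case of knots was left open
and, to the best of our knowledge, has remained so.

The difficulty is that the crossings of an unknown diagram of a knot do not belong to identifiable parts of the knot.
The same difficulty appears for composite and satellite knots, where the general bounds of Lackenby \cite{La1,La2}
lose a constant factor; see also Ketchell \cite{Ke}. The hard links have crossing numbers so close to one another
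that no such loss can be afforded.

Our starting point is the work of Dasbach and Lin \cite{DL1} on the head and the tail of the colored Jones polynomial.
They write the invariant as a sum of Kauffman brackets whose extreme degrees drift apart linearly in the color.
A single summand then governs the tail, and from it they read off the first Betti number of a state graph. For alternating
knots these Betti numbers count twist regions \cite{DL2}. We will take the same steps, with the length of a twist in
place of the color, and apply them to a minimal diagram about which nothing else is known.

We will show that it is NP-hard to decide, given a diagram of a knot $K$ and an integer $k$, whether $c(K)\le k$.
For every $\varepsilon>0$ it is even NP-hard to compute $c(K)$ up to an additive error of $c^{1/2-\varepsilon}$,
where $c$ is the number of crossings of the given diagram. Both statements follow from a lower bound
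(Theorem \ref{main}) for knots obtained by fusing the components of a link. Its error is additive, and linear in
the number of components.

The hard links of Section \ref{hard} are a variation on those of \cite{dMSS}. We owe to that paper the use of linking
numbers, parallel copies and guiding rails to encode an ordering problem. The passage from links to knots,
in Sections \ref{tail}--\ref{fusion}, is the new part.

\section{Background}

All knots are oriented. For a knot diagram $D$ let $c(D)$ be its number of crossings, $c_-(D)$ its number of negative
crossings and $w(D)$ its writhe. If a state $s$ has $\alpha(s)$ $A$-splicings, $\beta(s)$ $B$-splicings and $d(s)$ circles, then
$$\langle D\rangle=\sum_s A^{\alpha(s)-\beta(s)}(-A^2-A^{-2})^{d(s)-1},\qquad f_K=(-A^3)^{-w(D)}\langle D\rangle$$
are the Kauffman bracket and the Jones polynomial. At a positive crossing the $A$-splicing is the one that respects the
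orientation. The bracket of a link diagram is never zero, since its value at $A=1$ is, up to sign, a power of $2$.

The \emph{$B$-graph} of $D$ has a vertex for each of the $v$ circles of the all-$B$ state and an edge for each crossing.
It is connected, with first Betti number $b(D)=c(D)-v+1$. No exponent in $\langle D\rangle$ is less than
$-c(D)-2(v-1)$; see \cite[Chapter 5]{Li2}. Hence, whether or not $D$ is adequate,
\begin{equation}\label{deg}
\mindeg f_K\ \ge\ -6c(D)+6c_-(D)+2b(D).
\end{equation}

\begin{df}
A {\rm column} of $D$ is either a single crossing, of either sign, or a subdiagram in which two strands, oriented
the same way, form a braid with $M\ge2$ positive crossings. Its {\rm length} is its number of crossings.
We say that $D$ has {\rm at most $k$ columns} if its crossings are partitioned into at most $k$ columns.
\end{df}

Every crossing of a column except the last is followed by a bigon of that column.
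The \emph{crossing arc} of a crossing is the short vertical arc joining its two strands. Changing or splicing the
crossing alters the knot only near this arc.

Two crossings $x,y$ are \emph{interlaced} if the knot visits them in the order $x,y,x,y$. Let $I(D)$ be the number of
interlaced pairs, and $a_2(K)$ the coefficient of $z^2$ in the Conway polynomial. Polyak and Viro \cite{PV} showed
that, for any base point, $a_2(K)$ is the sum of $\operatorname{sign}(x)\operatorname{sign}(y)$ over the pairs
visited in the order: $x$ over, $y$ under, $x$ under, $y$ over.

\begin{lem}\label{casson}
If $D$ has at most $k$ columns, then $|4a_2(K)-I(D)|\le 5k\,c(D)$.
\end{lem}

\begin{proof}
Put the base point outside the columns. The knot runs through each column twice, in the same direction, going alternately
over and under. We compare the contributions to $4a_2$ and to $I$.

Take two columns of lengths $u$ and $u'$. Either all or none of the $uu'$ pairs between them are interlaced.
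If all are, and $u,u'\ge2$, they contribute $(u+e)(u'+e')$ to $4a_2$, with $|e|,|e'|\le1$.
If one length is $1$, the two contributions differ by at most $5uu'$. In every case they differ by at most $5(u+u')$.

Within a column of length $u$ all pairs are interlaced. The formula counts the pairs of positions $i<j$ in which $i$ has
a prescribed parity and $j$ the other one. Four times their number differs from $\binom u2$ by at most $2u$.
Summing these errors gives the claim.
\end{proof}

We also need some classical facts; see \cite{Li2,Mu}. Let $\sigma$ be the signature, normalized so that the positive
torus knot $T(2,N)$ has $\sigma=N-1$. It is additive under connected sum, a crossing change alters it by at most $2$,
and $|\sigma(K)|\le c(K)$. The Alexander polynomial of a knot is nonzero and has span at most $c(K)$.

\begin{df}
For a link $L$, let $\ell(L)$ be the least number of crossings between distinct components in a diagram of any link that has
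the same number of components and, up to sign, the same pairwise linking numbers as $L$.
\end{df}

\section{The tail of the Jones polynomial}\label{tail}

Suppose that a knot $K$ has a diagram $D_0$ with at most $h$ columns, each of length $1$ or of length at least $3h$.
Call the latter \emph{long}. Let $\rho$ be their number and $\Lambda$ their total length, so that $\Lambda\ge c(D_0)-h$.

In the bracket, a column of $M$ positive crossings equals
$$A^M\cdot 1+A^{M-2}\sum_{j=0}^{M-1}(-A^{-4})^j\cdot e,$$
where $1$ stands for two parallel strands and $e$ for a cap and a cup. The lowest exponent in the coefficient of $e$ is
$-3M+2$, which lies $4M-2$ below the exponent in the coefficient of $1$.

Expand all long columns in this way. Each of the resulting diagrams has at most $h$ crossings. Its states have at most $h+1$
circles, since they are states of the connected diagram in which each column is replaced by one crossing.
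Its bracket is therefore nonzero, with exponents in $[-3h,3h]$.

The summand with $e$ in all long columns has lowest exponent at most $-3\Lambda+2\rho+3h$. In every other summand all
exponents are at least $-3\Lambda+2\rho+(12h-2)-3h$, which is larger. So the tail of $\langle D_0\rangle$ comes from
the first summand alone. Since $\rho\le h$ and $w(D_0)\ge\Lambda-h$,
\begin{equation}\label{deg0}
\mindeg f_K\le -6\Lambda+8h.
\end{equation}

\begin{thm}\label{columns}
With $K$ and $D_0$ as above, every minimal diagram $D$ of $K$ has at most $21h$ columns, and $c(D)\ge c(D_0)-3h$.
\end{thm}

\begin{proof}
Write $c,c_-,b$ for the data of $D$. By (\ref{deg}) and (\ref{deg0}),
$$0\le 6c_-+2b\le 6(c-\Lambda)+8h\le 14h.$$
This gives the second claim. For the first we may assume $c>0$.

A minimal diagram has no nugatory crossing. Hence its $B$-graph has no vertex of valence $1$. For the same reason, a
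circle of valence $2$ has two distinct crossings attached on the same side, so it bounds a bigon of $D$.
The sum of $(\text{valence}-2)$ over all vertices is $2(b-1)$. Thus at least $v-2(b-1)=c-3(b-1)$ circles have valence $2$,
and at most $2c_-$ of these touch a negative crossing.

The $B$-splicing of a positive crossing joins the two incoming edges, and joins the two outgoing edges. So each remaining
circle consists of two edges that leave one positive crossing and enter another. A crossing is left by at most one such bigon
and entered by at most one. These bigons therefore string the crossings into at most $3(b-1)+2c_-$ columns, or into
a single closed one, which we cut open. In both cases there are at most $21h$ columns.
\end{proof}

\section{The position of a Conway sphere}

Let $Q$ be a union of disjoint spheres in $S^3$, each meeting $K$ transversely in a nonempty set.

\begin{df}
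A {\rm small disc} is an embedded disc $E$ with $E\cap Q=\partial E$ which meets $K$ transversely in at most two
interior points, of the same sign if there are two.
It is {\rm parallel} if it cobounds a ball with a disc $E'\subset Q$, where the interior of the ball misses $Q$ and
$K$ meets the ball in a product family of arcs from $E$ to $E'$.
We call $Q$ {\rm rigid} if every small disc is parallel.
\end{df}

For a parallel disc, replacing $E'$ by $E$ changes $Q$ by an isotopy of the pair $(S^3,K)$.
In the spirit of Menasco \cite{Me}, we now compare $Q$ with the crossing arcs of a diagram. The point of the next theorem
is that the bound does not depend on the lengths of the columns.

\begin{thm}\label{position}
Let $D$ be a diagram of $K$ with at most $k$ columns, and let $Q$ be rigid, with $p=|Q\cap K|$.
After an isotopy of $(S^3,K)$, the surface $Q$ meets at most $5k+7p$ of the crossing arcs of $D$.
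\end{thm}

\begin{proof}
Let $F$ be the oriented surface given by Seifert's algorithm. We let the two Seifert discs at each column leave it sideways.
Near a column, $F$ is then one checkerboard surface, and the bigons of the column lie in the other one.
Each bigon spans a disc, bounded by two edges and two crossing arcs, whose interior misses $F$.
Cutting $F$ along all crossing arcs gives one disc for each Seifert circle. These Seifert discs and the bigon discs
will be called \emph{cells}.

Put $Q$ in general position. Choose it to minimize first the number of points in which it meets crossing arcs, and then the
number of closed curves in which it meets cells. An innermost closed curve would bound a small disc, and
could be removed by rigidity without adding intersections with crossing arcs. So $Q$ meets the cells in arcs.
None of these has both ends on the same crossing arc, since an outermost such arc would allow us to remove two points.

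Call a crossing \emph{exceptional} if it is the last one of its column, or if $Q$ meets an edge of the bigon that follows it.
There are at most $k+p$ exceptional crossings. Let $y$ be the number of other crossings whose arcs meet $Q$.
It suffices to show that $y\le 4k+6p$.

In the bigon following one of these $y$ crossings, $Q$ appears as a nonempty family of parallel arcs from one
crossing arc to the other. Each edge $\kappa$ of the bigon lies in an outermost piece, its \emph{flap}.
The boundary of the flap consists of an arc in $Q$ and a path made of a piece of crossing arc, the edge $\kappa$, and
another piece of crossing arc. We call this path a \emph{turn}. There are $2y$ turns.

Now consider the Seifert discs that meet $Q$. Their oriented boundaries are cut by $Q$ into \emph{intervals}.
An interval is a turn, or a \emph{gap} contained in a single crossing arc, or else it is called \emph{stray}.
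A stray interval begins at a point of $Q\cap K$, or it begins on the arc of an exceptional crossing and continues along one of the
two outgoing edges. So the number $s$ of stray intervals satisfies
$$s\le p+2(k+p).$$

The arcs of $Q$ cut these Seifert discs into \emph{regions}. The \emph{degree} of a region is its number of intervals, which
is its valence in the dual tree. The interval of a region of degree $1$ is not a gap.

Starting at a turn, we walk into its region. If the region has degree $2$, we cross it to its other interval. If this is a gap,
we continue into the region on the other side of the crossing arc, and so on.
The walk can be retraced, so it visits no region twice.

\medskip
\noindent{\bf Claim:} No turn lies in a region of degree $1$, and no walk ends at a second turn.

\medskip
Suppose otherwise. Let $E$ be the union of the regions visited and the flaps of the one or two turns.
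It is a disc with boundary in $Q$ and interior disjoint from $Q$. Every sphere of $Q$ separates, so $E$ does not reach
an arc of $Q$ from both sides. Hence $E$ is embedded, except that the two turns may share a piece of crossing arc if their edges are consecutive.

Four sheets of the checkerboard surfaces meet along a crossing arc. Along each piece of crossing arc in a turn, $E$ is
folded and consists of two adjacent sheets. Push the fold slightly into the wedge between them.
If two turns share the piece, their wedges are opposite, so this makes $E$ embedded.
Push $E$ off the gaps it contains as well. Now $E$ misses all crossing arcs.

An edge $\kappa$ of a bigon goes under at one end and over at the other. At the first end $E$ has been pushed above $\kappa$,
and at the second end below it. So $K$ crosses $E$ once in $\kappa$. To find the sign, orient $E$ like $F$ and draw the column
pointing north. Its crossings are positive. Thus the western edge of a bigon goes from under to over and has $F$ on
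its left, where the normal of $F$ points up. The eastern edge goes from over to under and has $F$ on its right, where
the normal points down. Both signs are positive, so $E$ is a small disc.

By rigidity, $E$ is parallel to a disc $E'\subset Q$. The two pieces of crossing arc in a turn are attached to the two ends of
$\kappa$, so they lie on opposite sides of $E$. Hence one of them ends on $E'$. Replacing $E'$ by $E$ then lowers the
number of intersections with crossing arcs. This contradiction proves the claim.

\medskip
By the claim, there are at most $s$ regions of degree $1$. In a forest, the valences that are at least $3$ add up to at most
three times the number of leaves. So at most $3s$ intervals lie in regions of degree at least $3$.
Every walk stops at one of these intervals or at a stray one, and different walks stop at different intervals.
Therefore $2y\le 4s\le 8k+12p$.
\end{proof}

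\section{The fusion of a link}\label{fusion}

Let $L=x_0\cup\dots\cup x_q$, with $q\ge1$, be an oriented link whose components are unknotted.
For $j=1,\dots,q$ join $x_{j-1}$ to $x_j$ by a band compatible with the orientations. The bands are disjoint and meet
$L$ only at their ends. Fix a diagram of the link and the bands in which $x_0$ and $x_q$ form a positive column of length $N_0$.

For odd $N\ge3$, let $T$ be the pretzel tangle made of two vertical twists of $N$ crossings, placed side by side.
One of its strands runs from the upper left end to the upper right end. We orient the other one from the lower right to the
lower left. Both strands then go down the first twist and up the second. We take all crossings positive, so that $T$ consists
of two columns. Its ends are oriented like the two edges of a horizontal band.

Let $K$ be the band sum, with a copy of $T$ inserted at each of the two ends of each band, and let $D_0$ be the resulting diagram.
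It has $4q$ columns of length $N$ and one of length $N_0$. Let $h$ be $4q+1$ plus the number of its other crossings.
This number does not depend on $N$ or $N_0$. We assume
\begin{equation}\label{large}
N\ge 10^4h,\qquad N_0\ge 400q^2N.
\end{equation}

Put $r=2q$. Let $B_1,\dots,B_r$ be the balls containing the copies of $T$, in their order from $x_0$ to $x_q$, and let
$Q=\bigcup\partial B_i$. The knot meets $B_i$ in two strands $a_i,a_i'$, which it visits in the order
\begin{equation}\label{order}
a_1,\dots,a_r,a_r',\dots,a_1'.
\end{equation}

Outside the balls, $K$ coincides with a chain of unknots $z_0,\dots,z_r$. Here $z_{2j}=x_j$, and $z_{2j-1}$ is the boundary of the
middle part of the $j$-th band. The ball $B_i$ meets only $z_{i-1}$ and $z_i$, each in an unknotted arc.
If $|i-j|\ge2$, then $\lk(z_i,z_j)$ does not change when these arcs are replaced by other arcs in the same balls.
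Note that $\lk(z_0,z_r)\ne0$, because $N_0>h$.

\begin{lem}\label{rigid}
$Q$ is rigid.
\end{lem}

\begin{proof}
Let $E$ be a small disc with boundary on $\partial B_i$. If it has two punctures, then their signs force $\partial E$ to
separate the two points where $K$ enters $B_i$ from the two where it leaves.

\medskip
\noindent{\bf Case 1:} $E$ lies in $B_i$.
We use \cite[Theorem 5]{Li1}: a two-string tangle is rational if and only if its double branched cover is a solid torus, and it is
prime (no local knot, and no disc separating the strings) if and only if the cover is irreducible and boundary-irreducible.
The cover of $T$ is Seifert fibered over a disc, with two exceptional fibers of order $N$. So $T$ is prime, which settles
discs with at most one puncture.

A disc with two punctures lifts to an incompressible annulus. The base orbifold has negative Euler characteristic, so the annulus
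is boundary-parallel or isotopic to a union of fibers \cite[Chapter VI]{Ja}. A fiber on the boundary covers the curve that separates the left ends
of $T$ from the right ends. This curve divides the four ends differently from $\partial E$. So the annulus is boundary-parallel.
It cuts off a solid torus in which it is longitudinal. Hence $E$ cuts off a rational tangle which is a product over $E$.

\medskip
In the remaining cases $E$ lies outside the balls.

\medskip
\noindent{\bf Case 2:} $E$ has no puncture.
The two ends of $z_{i-1}$ on $\partial B_i$ lie on one side of $\partial E$, and so do the two ends of $z_i$.
If these sides differ, then $E$ and a disc in $B_i$ form a sphere that separates the chain $z_0,\dots,z_{i-1}$ from the chain $z_i,\dots,z_r$, after
we rechoose the arcs in $B_i$. This contradicts $\lk(z_0,z_r)\neq0$. So $\partial E$ bounds an unpunctured disc in $Q$, and $E$ is parallel.

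\medskip
\noindent{\bf Case 3:} $E$ has one puncture.
Then $\partial E$ bounds a once-punctured disc $E'\subset\partial B_i$. Let $U$ be the ball bounded by $E\cup E'$ on the side away from $B_i$.
By parity both punctures lie on the same curve of the chain, say $z_i$; the case of $z_{i-1}$ is symmetric.
Then $z_0,\dots,z_{i-1}$ lie outside $U$. If $U$ contained one of the balls, it would contain $z_{i+1},\dots,z_r$, again contradicting
$\lk(z_0,z_r)\ne0$. So $K\cap U$ is a subarc of the unknot $z_i$. It is unknotted in $U$, and $E$ is parallel.

\medskip
\noindent{\bf Case 4:} $E$ has two punctures.
Each of $z_{i-1}$ and $z_i$ has its ends on different sides of $\partial E$, so each contains one puncture.
One of these two curves runs along the edges of a band. Let $\Omega$ be the part of this band outside the balls, a rectangle with one side on
$\partial B_i$. Suppose that $E$ is not parallel and, subject to this, meets $\Omega$ in as few components as possible.

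A circle of $E\cap\Omega$ that is innermost in $\Omega$ bounds an unpunctured disc in $E$, because the punctures have the same sign. It could be removed by an isotopy.

If some arc of $E\cap\Omega$ has both ends on $\partial B_i$, we boundary-compress $E$ along an outermost one. This writes $E$ as a band sum of two
small discs. If one of them is unpunctured, then by Case 2 the other is isotopic to $E$, against minimality.
Otherwise both are parallel to once-punctured discs in $Q$, by Case 3. These are not nested, since $\partial E$ is essential.
So their band sum $E$ is parallel.

Hence $E\cap\Omega$ is a single arc from a puncture to $\partial B_i$, which cuts a triangle off $\Omega$.
The frontier of a neighborhood of the union of $E$ and this triangle consists of a copy of $E$ and a once-punctured disc.
The latter is parallel by Case 3. Its product region, together with the neighborhood, is a product region for $E$. This is a contradiction.
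\end{proof}

The next lemma is a coloring argument of the kind used for persistent tangles; compare \cite{Kr,SW}.

\begin{lem}\label{persistent}
Every knot that contains the oriented tangle $T$ has crossing number at least $N-1$.
\end{lem}

\begin{proof}
Let $-t\neq1$ be an $N$-th root of unity. The Burau matrix of a crossing has eigenvalues $1$ and $-t$, so its $N$-th power is the identity.
Take a diagram of the knot that displays $T$. Label the two arcs joining its columns by $1$, and the four ends and everything outside $T$ by $0$.
These labels extend over both columns to a nonconstant solution of the Alexander relations at $t$.
Thus the Alexander polynomial has at least $N-1$ distinct nonzero roots.
\end{proof}

Now let $D$ be a minimal diagram of $K$. By Theorem \ref{columns} it has at most $21h$ columns. We have $|Q\cap K|=8q\le2h$.
By Lemma \ref{rigid} and Theorem \ref{position}, we may assume that at most $120h$ crossing arcs of $D$ meet $Q$.
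Here the balls and the curves $z_i$ are carried along by the isotopy.

\begin{lem}\label{mixed}
Each ball $B_i$ contains a crossing arc of $D$ that joins $a_i$ to $a_i'$.
\end{lem}

\begin{proof}
Let $\mu_i$ be the number of crossing arcs contained in $B_i$, and $\nu_i$ the number disjoint from $B_i$.
At most $\mu_i+120h$ arcs meet $B_i$. So the other crossings form at most $21h+\mu_i+120h$ runs of consecutive crossings in the columns.
Change every second crossing in each run. The new knot still meets $B_i$ in $T$, and Reidemeister II moves reduce each run to at most one crossing.
Lemma \ref{persistent} gives $2\mu_i+261h\ge N-1$, so $\mu_i\ge N/3$. There are at least two balls, so $\nu_i\ge N/3$ as well.

Put $c_0=c(D_0)$. By Theorem \ref{columns}, $\mu_i+\nu_i\ge c_0-123h\ge c_0/2$. Hence
\begin{equation}\label{many}
\mu_i\nu_i\ge Nc_0/12.
\end{equation}

Let $J$ denote the number of pairs of crossings of a diagram that are \emph{not} interlaced.
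By (\ref{order}), the $N_0$ crossings in the column between $x_0$ and $x_q$ are interlaced with one another and with all $4qN$ crossings of the copies of $T$.
Thus $J(D_0)\le hc_0+8q^2N^2$. We apply Lemma \ref{casson} to both diagrams and use $c(D)\le c_0$ and (\ref{large}):
$$J(D)\le J(D_0)+5hc_0+105hc_0\le 111hc_0+8q^2N^2<Nc_0/30.$$

Suppose that every crossing arc in $B_i$ has both ends on the same strand. Then none of these crossings is interlaced with a crossing whose arc misses $B_i$.
So $J(D)\ge\mu_i\nu_i$, which contradicts (\ref{many}).
\end{proof}

We can now cut the minimal diagram apart.

\begin{thm}\label{main}
If (\ref{large}) holds, then
$$c(K)\ge \ell(L)+4q(N-1).$$
\end{thm}

\begin{proof}
In each $B_i$ choose a crossing $v_i$ as in Lemma \ref{mixed}, and splice $D$ at $v_1,\dots,v_r$ according to the orientation.
By (\ref{order}) we get a diagram of a link $Z_0\cup\dots\cup Z_r$. The component $Z_i$ is obtained from $z_i$ by replacing its arcs in the balls with other,
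possibly knotted, arcs. Let $c_{ij}$ be the number of crossings between $Z_i$ and $Z_j$, and $c_{ii}$ the number of self-crossings of $Z_i$.

The components of even index have the linking numbers of $L$. So there are at least $\ell(L)$ crossings between distinct ones.
It remains to show that
\begin{equation}\label{near}
\sum_{i=0}^r c_{ii}+\sum_{i=1}^r c_{i-1,i}\ \ge\ 2r(N-1).
\end{equation}

Let $\alpha_i$ and $\alpha_i'$ be the signatures of the knots tied in the arcs $Z_{i-1}\cap B_i$ and $Z_i\cap B_i$, and set $\alpha_0'=\alpha_{r+1}=0$.
Since $z_i$ is unknotted,
\begin{equation}\label{self}
c_{ii}\ge\sigma(Z_i)=\alpha_i'+\alpha_{i+1}.
\end{equation}

Let $K_i$ be the knot obtained from $Z_{i-1}\cup Z_i$ by restoring the crossing $v_i$. It meets $B_i$ in $T$.
Apart from the local knots in the neighboring balls, it consists of $T$, closed on one side by an unknotted component of $L$ and on the other side by
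the edge of a band, which can be retracted. This closure of $T$ is $T(2,N)\#T(2,N)$. Therefore
$$\sigma(K_i)=2(N-1)+\alpha_{i-1}'+\alpha_{i+1}.$$
By changing at most $c_{i-1,i}/2$ crossings we can put one of $Z_{i-1},Z_i$ above the other, which turns $K_i$ into $Z_{i-1}\#Z_i$. Hence
\begin{equation}\label{adjacent}
c_{i-1,i}\ge\sigma(K_i)-\sigma(Z_{i-1})-\sigma(Z_i)=2(N-1)-\alpha_i-\alpha_i'.
\end{equation}
In the sum of all inequalities (\ref{self}) and (\ref{adjacent}) the unknown signatures cancel, and we obtain (\ref{near}).
\end{proof}

\section{Example}

Let $L$ be the split union of $T(2,N_0)$, with $N_0$ even, and the torus link $T(j,j)$, drawn as a closed $j$-braid. Here $q=j+1$.
Any two components of $T(j,j)$ have linking number $\pm1$, so $\ell(L)=N_0+j(j-1)$.

Join $x_0$ to the outermost strand of the braid, each strand to the next one, and the innermost strand to $x_q$.
Only the last band has crossings. It passes over $j-1$ strands, and may need a half twist to match the orientations.
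For $N$ and $N_0$ as in (\ref{large}), Theorem \ref{main} and the diagram $D_0$ give
$$j(j-1)-4(j+1)\ \le\ c(K)-N_0-4qN\ \le\ j(j-1)+2j.$$
So the quadratically many crossings of the torus link survive the fusion, up to an error linear in $j$.

\section{The hardness of the crossing number}\label{hard}

We need hard links whose good diagrams are explicit enough for us to follow the bands.

Let $\omega$ be a word in the letters $1,\dots,m$ in which every letter occurs $d$ times. For an ordering $\pi$ of the letters, let
$\inv(\pi)$ be the number of pairs of positions in $\omega$ that carry distinct letters in the order opposite to $\pi$.
Given an integer $t$ with $0\le t\le(md)^2$, call $(\omega,t)$ \emph{solvable} if $\inv(\pi)\le t$ for some $\pi$.
The following is essentially due to Eades and Wormald \cite{EW}.

\begin{lem}\label{word}
It is NP-hard to decide whether $(\omega,t)$ is solvable.
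\end{lem}

\begin{proof}
By Karp \cite{Ka} it is NP-hard to decide whether the vertices $1,\dots,m$ of a directed graph can be ordered with at most a given number of backward arcs.
For each arc $(u,v)$ write down the block $uv\,\eta\,\bar\eta\,uv$, where $\eta$ lists the other vertices and $\bar\eta$ is its reverse.
Let $\omega$ be the product of the blocks.

Any two letters give $4$ inversions between any two blocks. Inside the block of $(u,v)$ they give $2$, except for the pair $\{u,v\}$.
That pair gives $1$ if $u$ precedes $v$ in $\pi$, and $3$ otherwise.
So $\inv(\pi)$ is a known constant plus twice the number of backward arcs.
\end{proof}

We build a weighted graph $\Gamma$ from $(\omega,t)$. On the boundary of a square put $2m+1$ vertices on the left side, $2m+1$ on the right side, and
$md$ on the bottom, the last ones labelled from left to right by $\omega$. Join consecutive vertices to form the \emph{rim}, and join them all to an outside vertex to form a wheel.

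For $j=1,\dots,2m+1$, counted from the top, the $j$-th \emph{rail} is a path of two edges from the $j$-th left vertex through a new vertex $y_j$ to the $j$-th right vertex.
For each letter $u$ add a \emph{post} from $y_u$ to $y_{m+1+u}$, and $d$ \emph{legs} from $y_{m+1+u}$ to the bottom vertices labelled $u$.
The two rails, the post and the legs of $u$ form a tree $\Gamma_u$. Let $\Gamma_0$ be the middle rail.

Put
$$M=(t+1)m^2+d\binom m2,\qquad g=M+t+1,\qquad X=gM+t.$$
Legs have weight $1$, posts have weight $t+1$, edges of rails have weight $g$, and edges of the wheel have weight $X+1$.
The \emph{cost} of a drawing is the sum, over all crossings of distinct edges, of the product of their weights.

An ordering $\pi$ gives a \emph{standard drawing}. The rails are horizontal, and the posts are vertical, in the order $\pi$ from left to right.
The legs of each letter descend side by side past the last rail and then run straight to their ends.
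Each post crosses $m$ rails, and each leg of $u$ crosses $m-u$ rails. The cost is $gM+\inv(\pi)$.

\begin{lem}\label{graph}
If $\Gamma$ has a drawing in the sphere of cost at most $X$, then $(\omega,t)$ is solvable.
\end{lem}

\begin{proof}
We may assume that no edge crosses itself. No edge of the wheel is crossed, so the wheel has its unique embedding.
Each $\Gamma_u$, $0\le u\le m$, lies in the face bounded by the rim, because no triangular face contains all of its ends.
Since $g^2>X$, the rails are disjoint simple arcs across this face. So the posts and legs must cross the same rails as in a standard drawing, at a cost of $gM$.
As only $t$ remains, every other crossing is between two legs.

Let $\pi$ be the order in which the posts cross the middle rail. Each leg, continued along its post, is a path from the bottom to the middle rail in the disc below that rail.
For every inversion of $\pi$ two such paths have interlaced ends, so the two legs cross. Hence $\inv(\pi)\le t$.
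\end{proof}

Next we turn a standard drawing into a link diagram $D_\pi$. Put $W=4X+1$, and replace each vertex by $W$ small concentric circles.
Replace each edge $e$, of weight $w_e$, by $w_e$ thin nested loops along it. Each loop clasps each circle at both ends of $e$, with two crossings per clasp.
Where $\Gamma_u$ crosses $\Gamma_v$ with $u>v$, the loops of $\Gamma_u$ pass over.
If $\inv(\pi)\le t$, the number of crossings of $D_\pi$ is at most
$$Y=4W\sum_e w_e+4X.$$

We may take all standard drawings to agree outside a slightly smaller square. Over the smaller square, place the part of the link that belongs to $\Gamma_u$ in a thin slab at height $u$.
The tree $\Gamma_u$ is drawn without self-crossings, and a change of $\pi$ moves it by an isotopy of the square fixing the boundary. We can perform this isotopy in its own slab.
So all $D_\pi$ represent one link $L_1$. Its components are unknotted.

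\begin{lem}\label{link}
If $\ell(L_1)\le Y$, then $(\omega,t)$ is solvable.
\end{lem}

\begin{proof}
Take a diagram realizing $\ell(L_1)$. The \emph{excess} of two components is their number of crossings minus twice the absolute value of their linking number.
It is even and nonnegative, and the excesses add up to at most $4X$. So at most $4X<W$ components belong to a pair with positive excess.

For each vertex choose a circle that belongs to no such pair. It crosses each loop of each incident edge twice, and it crosses no other component.
Every loop of an edge $e$ then contains two non-overlapping arcs that join the chosen circles at the ends of $e$ and have interiors disjoint from all chosen circles.

For each $e$ pick one of these $2w_e$ arcs, uniformly and independently. In the projection of each chosen circle, contract a tree containing the ends of the picked arcs and discard the rest.
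This gives a drawing of $\Gamma$. A crossing between loops of distinct edges $e,f$ appears in it with probability at most $1/(4w_ew_f)$, and there are at most $4X$ such crossings.
The expected cost is at most $X$, and Lemma \ref{graph} applies.
\end{proof}

Together with Theorem \ref{main}, this gives the result announced in the introduction.

\begin{thm}[Hardness of the crossing number of knots]
It is NP-hard to decide, given a diagram of a knot $K$ and an integer $k$, whether $c(K)\le k$.
Moreover, for every $\varepsilon>0$ it is NP-hard to compute $c(K)$ up to an additive error of $c^{1/2-\varepsilon}$ from a diagram with $c$ crossings.
\end{thm}

\begin{proof}
Let $\lambda$ be the number of components of $L_1$. It is polynomial in the length of $\omega$.
Place a copy $x_0\cup x_q$ of $T(2,N_0)$ beside $L_1$. By $\lambda+1$ arcs, join $x_0$ to the first component of $L_1$, each component to the next, and the last one to $x_q$.
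We let the two arcs at a component arrive from opposite sides in the diagram.

An arc that ends on a component belonging to $\Gamma_u$ follows that tree to the rim, inside the slab of $\Gamma_u$. The rest of every arc lies outside the smaller square.
The isotopies of the slabs carry the arcs along. So we get a picture of the same link with the same arcs for every $\pi$.
Each arc runs along each edge at most twice, and two edges of a standard drawing cross at most once.
Hence the number of crossings that involve the arcs is at most a fixed polynomial $P\ge1$ in $\lambda$, for all $\pi$.

Choose $n\ge10P+16\lambda$. Replace $L_1$ by its blackboard $n$-cable, and let $L$ be the union of this cable with $T(2,N_0)$. Then $q=n\lambda+1$.
Thicken the arcs to flat bands, and join consecutive parallel copies of each component by short flat bands, which create no crossings.
Orient the components compatibly with the bands. If necessary, put a half twist in the last band so that $x_0$ and $x_q$ form a positive column.

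Let $h$ be computed from the picture for one fixed ordering. Take the least odd $N$, and then the least even $N_0$, that satisfy (\ref{large}).
Let $K$ be the knot of Section \ref{fusion}, and put
$$k=N_0+4qN+n^2Y+5nP.$$
If $n$ is polynomial in $\lambda$, then $k$ and the diagram $D_0$ can be produced in polynomial time.

Suppose that $(\omega,t)$ is solvable. The picture for an ordering with $\inv(\pi)\le t$ is then a diagram of $K$ with at most $k$ crossings.

Suppose that it is not. Then $\ell(L_1)\ge Y+1$ by Lemma \ref{link}. In any diagram with the linking numbers of $L$, choose at random one of the $n$ copies of each component of $L_1$.
The chosen components have at least $Y+1$ mutual crossings, and a crossing between copies of distinct components is retained with probability $n^{-2}$.
Counting also the crossings between $x_0$ and $x_q$, we get $\ell(L)\ge N_0+n^2(Y+1)$. By Theorem \ref{main},
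$$c(K)\ \ge\ k+n^2-5nP-4q\ \ge\ k+n^2/2.$$
With Lemma \ref{word} this proves the first statement.

Up to factors polynomial in $\lambda$, the number $q$ is at most $n$, the numbers $h$ and $N$ are at most $n^2$, and $c(D_0)$ is at most $n^4$.
If $n$ is a large enough power of $\lambda$, depending on $\varepsilon$, then $c(D_0)^{1/2-\varepsilon}<n^2/4$.
An estimate with this error still tells the two cases apart.
\end{proof}

\noindent{\bf Remark:} We do not show that the problem lies in NP. Since the long columns account for almost all crossings of $K$,
the construction also says nothing about approximating $c(K)$ within a constant factor.

\end{document}
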